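# Mutation equivalence of quivers is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quiver on 535 vertices such that no algorithm decides whether a given quiver is mutation equivalent to it. This settles a problem of Fomin, Williams and Zelevinsky in the negative. The cluster modular group of this quiver is not finitely generated. In contrast, we prove that mutation-acyclicity is decidable for quivers with any number of vertices. This was previously known for at most four vertices.

## 1. Introduction

A *quiver* is a finite directed multigraph without loops or 2-cycles. Two quivers are *mutation equivalent*, written $Q\sim Q'$, if a sequence of Fomin–Zelevinsky mutations [FZ] takes $Q$ to a quiver isomorphic to $Q'$. A quiver is *mutation-acyclic* if it is mutation equivalent to a quiver without directed cycles. The *height* of a quiver is its largest arrow multiplicity.

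Deciding mutation equivalence amounts to deciding when two quivers define the same cluster structure. Fomin, Williams and Zelevinsky ask for an algorithm [FWZ, Problem 2.6.12].

### Previous results

Mutation equivalence is decidable for quivers with at most three vertices [ABBS] (see also [BBH]), for quivers of finite mutation type (classified in [FST]), and for pairs of acyclic quivers [CK]. Armstrong-Williams, Hirst, Jackson and Lee [AHJL] recently proved that mutation-acyclicity is decidable for four vertices. They deduced that mutation equivalence of two four-vertex quivers is decidable when one of them is mutation-acyclic. Their method is a computable bound on the height along a suitable mutation sequence.

On the negative side, Fomin and Neville [FN] constructed long mutation cycles, which obstruct descent algorithms. Soukup [So] proved that some related reachability problems are NP-hard, and discussed both undecidability and the possibility of a general bound on mutation sequences. Decidability of mutation equivalence remained open, as did decidability of mutation-acyclicity for five or more vertices.

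### New results

**Theorem A.** *Let $K=\langle X,Y\mid W_1,\dots,W_q\rangle$ be an infinite group. One can construct a connected quiver $Q_K$ with $40q+55$ vertices, and a polynomial-time map from group words $w$ in $X,Y$ to connected quivers $Q_{K,w}$ on the same vertices, such that*
$$Q_{K,w}\sim Q_K\iff w=1\text{ in }K.$$

**Corollary B.** *There is a connected quiver $Q_*$ on $535$ vertices with the following properties.*

1. *No algorithm decides whether a given quiver is mutation equivalent to $Q_*$.*
2. *For $Q\sim Q_*$, no computable function of the height of $Q$ bounds the number of mutations needed to reach a copy of $Q_*$. No such function bounds the height through which one must pass.*
3. *No uniformly computable sequence of integer-valued mutation invariants separates $Q_*$ from all quivers inequivalent to it.*

*Mutation equivalence of $n$-vertex quivers, labeled or unlabeled, is undecidable for every fixed $n\ge535$. The general problem is many-one equivalent to the halting problem.*

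Cluster modular groups of finite mutation type are finitely generated (see [Is]). Our construction shows that this fails in general.

**Theorem C.** *The cluster modular group of $Q_*$ has a subgroup of finite index that is free of infinite rank. In particular, it is not finitely generated.*

Finally, we solve Problem 1 of [AHJL] in every rank.

**Theorem D.** *There is an algorithm that decides whether a given quiver, with any number of vertices, is mutation-acyclic. Mutation equivalence is decidable for pairs of quivers of which at least one is mutation-acyclic.*

The proof of Theorem D gives no explicit bound on the running time. We also do not know the least number of vertices for which mutation equivalence is undecidable.

### Method

Inoue, Ishibashi and Oya [IIO] realized Kac–Moody Weyl groups by mutation sequences. We take the case $m=2$ of their quivers $Q_m(\mathfrak g)$ and attach extra vertices. The Weyl group acts linearly on the arrows joining the extra vertices to the rest.

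The main difficulty is to show that arbitrary mutation sequences, including those that mutate the extra vertices, give no further equivalences between quivers of this shape. We do this in Section 3 by recognizing a cluster as the set of cluster variables of degree at most one for a suitable grading. Section 4 uses this rigidity to encode cosets of certain matrix groups as mutation classes. Section 5 encodes the word problem in these cosets, by a variant of Mihailova's fiber product [Mi]. Section 6 proves Theorem D and is independent of the rest.

## 2. Preliminaries

We identify a quiver with its skew-symmetric integer matrix $B=(b_{uv})$. Mutation at $k$ negates row and column $k$, and replaces every other entry by
$$b_{uv}+\tfrac12\bigl(|b_{uk}|\,b_{kv}+b_{uk}\,|b_{kv}|\bigr).\tag{2.1}$$
A *seed* $(x,B)$ also has a *cluster* $x=(x_v)$ of free generators of a rational function field over $\mathbb Q$. Mutation at $k$ replaces $x_k$ by $x_k'=P_k/x_k$, where
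$$P_k=\prod_v x_v^{[b_{kv}]_+}+\prod_v x_v^{[-b_{kv}]_+},\qquad [b]_+=\max(b,0).$$
All vertices are mutable. Mutations are involutions, and mutations at nonadjacent vertices commute.

The seeds of a cluster algebra are those obtained from an initial seed by mutations and relabelings. The entries of their clusters are the *cluster variables*. The *upper cluster algebra* consists of the functions that are Laurent polynomials over $\mathbb Q$ in every cluster.

We use three published theorems, valid for all quivers.

- **(F1)** Every cluster variable is a Laurent polynomial with nonnegative coefficients in every cluster [FZ, LS].
- **(F2)** A cluster variable that is a polynomial in a cluster belongs to that cluster [CKLP, Corollary 3.4].
- **(F3)** If the clusters of two seeds of a cluster algebra differ by a relabeling, their matrices differ by the same relabeling [GSV], [CKLP, Corollary 3.6].

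We also use three elementary facts.

**Gradings** (see [Gr]). Let $\delta$ be an integer vector with $B\delta=0$, and put $\deg x_v=\delta_v$. Then each $P_k$ is homogeneous, and (2.1) shows that the degree vector of a mutated seed lies in the kernel of the mutated matrix. By induction, every cluster variable is homogeneous, and the degree vector of every seed lies in the kernel of its matrix.

**Divisibility.** Suppose $f=\sum_m f_mx_k^m$, with the $f_m$ free of $x_k$, is a Laurent polynomial both in $x$ and in its mutation at $k$. Then
$$P_k^{\,h}\text{ divides }f_{-h}\text{ in the Laurent polynomial ring, for every }h\ge1.\tag{2.2}$$
Indeed, $f_{-h}P_k^{-h}$ is the coefficient of $(x_k')^h$ in the second expansion.

**Widths.** Fix a linear function on exponent vectors. The *width* of a nonzero Laurent polynomial is the maximum minus the minimum of this function over its monomials. The width of a product is the sum of the widths of its factors.

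## 3. A rigidity theorem

### 3.1. Doubled quivers

Fix a finite set $S$ and a skew-symmetric integer matrix $E=(e_{st})_{s,t\in S}$. Put $c_{st}=|e_{st}|$. Throughout this section we assume
$$\det E\ne0,\qquad\text{and for every }s\text{ there is }t\text{ with }c_{st}\ge4.\tag{3.1}$$

Let $J$ be another finite set, $\Lambda=(\lambda_{js})$ an integer $J\times S$ matrix, and $\Theta=(\theta_{jj'})$ a skew-symmetric integer $J\times J$ matrix. The quiver $Q(\Lambda,\Theta)$ has vertex set $(S\times\{\pm1\})\sqcup J$ and matrix
$$b_{(s,\varepsilon),(t,\eta)}=\varepsilon\eta\,e_{st},\qquad b_{j,(s,\varepsilon)}=\lambda_{js},\qquad b_{jj'}=\theta_{jj'}.$$
Its full subquiver on $S\times\{\pm1\}$ is the *core*.

The *move* $R_s$ mutates at the two nonadjacent vertices $(s,+)$ and $(s,-)$, and then exchanges their labels. It is an involution on seeds. The moves $R_s$ and $R_t$ commute if $c_{st}=0$.

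Define a reflection $\rho_s$ on column vectors $d\in\mathbb Z^S$ by
$$(\rho_sd)_s=-d_s+\sum_tc_{st}d_t,\qquad(\rho_sd)_t=d_t\quad(t\ne s).$$
Thus $\Lambda\rho_s$ is obtained from $\Lambda$ by adding $c_{st}$ times column $s$ to each column $t\ne s$, and then negating column $s$.

**Lemma 3.1.** *The move $R_s$ takes $Q(\Lambda,\Theta)$ to $Q(\Lambda\rho_s,\Theta')$, where*
$$\theta'_{jj'}=\theta_{jj'}+\lambda_{js}|\lambda_{j's}|-|\lambda_{js}|\lambda_{j's}.$$

*Proof.* Neither of the two mutations changes the arrows at the other mutated vertex. So for $u,v\ne(s,\pm)$, the entry $b_{uv}$ increases by
$$\tfrac12\sum_{\varepsilon=\pm1}\Bigl(|b_{u,(s,\varepsilon)}|\,b_{(s,\varepsilon),v}+b_{u,(s,\varepsilon)}\,|b_{(s,\varepsilon),v}|\Bigr).$$
If $u,v$ are in the core, the summand is odd in $\varepsilon$, so the increase is zero. If $u=j$ and $v=(t,\eta)$, the increase is $\lambda_{js}c_{st}$. If $u=j$ and $v=j'$, it is the stated change in $\theta_{jj'}$.

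All arrows at $(s,\pm)$ are reversed. Exchanging the two labels restores the core and leaves each $\lambda_{js}$ negated. ∎

For $d\in\mathbb Z^S$, let $\hat d$ be the vector with $\hat d_{(s,\varepsilon)}=d_s$ and $\hat d_j=0$ for $j\in J$.

**Lemma 3.2.** *Let $B$ be the matrix of $Q(\Lambda,\Theta)$. If $\Lambda d=0$, then $B\hat d=0$, and $R_s$ changes the degree vector $\hat d$ to $\widehat{\rho_sd}$. If the rows of $\Lambda$ are linearly independent, every integer vector in $\ker B$ has the form $\hat d$ with $\Lambda d=0$.*

*Proof.* For any vector $\delta$,
$$(B\delta)_j=\sum_s\lambda_{js}(\delta_{s,+}+\delta_{s,-}),\qquad (B\delta)_{s,\varepsilon}=\varepsilon\sum_te_{st}(\delta_{t,+}-\delta_{t,-})-\sum_j\lambda_{js}\delta_j.$$
This gives $B\hat d=0$. Both exchange binomials at $(s,\pm)$ have degree $\sum_tc_{st}d_t$, which gives the effect of $R_s$.

Now let $B\delta=0$, and add and subtract the equations at $(s,+)$ and $(s,-)$. Independence of the rows of $\Lambda$ gives $\delta_j=0$ for all $j$. Invertibility of $E$ gives $\delta_{t,+}=\delta_{t,-}$ for all $t$. The equations indexed by $J$ then say that $\Lambda d=0$. ∎

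### 3.2. Elements of low degree

Call $d\in\mathbb Z^S$ *reduced* if
$$d_s\ge1\quad\text{and}\quad\sum_tc_{st}d_t\ge2d_s\qquad\text{for all }s.$$
The all-ones vector $\mathbf 1$ is reduced, by (3.1).

We first consider the core alone, that is, the case $J=\varnothing$. Write $a=(a_{s,\varepsilon})$ for its initial cluster and $U$ for its upper cluster algebra.

**Lemma 3.3.** *Let $d$ be reduced and put $\deg a_{s,\varepsilon}=d_s$. Every homogeneous element of $U$ of degree at most $1$ is a linear combination of $1$ and the variables $a_{s,\varepsilon}$.*

*Proof.* Give $a_{s,\pm}$ the *weight* $\omega_s$, the $s$-th standard basis vector of $\mathbb Z^S$. By Lemma 3.2, each coordinate of the weight is a grading in which all cluster variables are homogeneous. Hence the weight components of an element of $U$ lie in $U$. It suffices to treat a nonzero $f\in U$ of a single weight $\mu$, with $\deg f=\mu\cdot d\le1$.

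In the core, the vertices $(s,+)$ and $(s,-)$ have the same exchange binomial $P_s$. It has weight $\sum_tc_{st}\omega_t$, and width $c_{st}$ in the exponent of $a_{t,+}$. The move $R_s$ preserves the core quiver. Therefore the field automorphism
$$\sigma_s:\quad a_{s,\varepsilon}\mapsto\frac{P_s}{a_{s,-\varepsilon}},\qquad a_{t,\eta}\mapsto a_{t,\eta}\quad(t\ne s)$$
permutes the clusters and preserves $U$. It multiplies $a_{s,+}$ and $a_{s,-}$ by the same factor, so
$$\sigma_sf=f\cdot\Bigl(\frac{P_s}{a_{s,+}a_{s,-}}\Bigr)^{\mu_s},\qquad \deg\sigma_sf=\deg f+\mu_s\Bigl(\sum_tc_{st}d_t-2d_s\Bigr).\tag{3.2}$$

*Step 1: all coordinates of $\mu$ are nonnegative.* Let $\ell(f)$ be the sum of the widths of $f$ in the individual variables. Suppose there is a counterexample $f$ of degree at most $1$. Choose one with $\ell(f)$ minimal, and choose $s$ with $\mu_s<0$.

By (3.2), $f$ is the product of the Laurent polynomial $\sigma_sf$, a positive power of $P_s$, and a Laurent monomial. Thus $\ell(\sigma_sf)<\ell(f)$. Since $d$ is reduced, $\deg\sigma_sf\le\deg f\le1$. By minimality, the weight $\mu'$ of $\sigma_sf$ is nonnegative.

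Now $\mu'_s=-\mu_s\ge1$ and $\mu'\cdot d\le1$. This forces $\mu'=\omega_s$, $d_s=1$ and $\mu_s=-1$. Then (3.2) gives
$$\deg f=1+\sum_tc_{st}d_t-2\ge3,$$
a contradiction.

Since $\mu\cdot d\le1$, it follows that $\mu$ is zero or a standard basis vector.

*Step 2: $f$ is a polynomial.* Otherwise let $-h\le-1$ be the smallest exponent of any variable in $f$, attained by $a_{s,\varepsilon}$. Choose $t$ with $c_{st}\ge4$. By (2.2), the nonzero coefficient of $a_{s,\varepsilon}^{-h}$ in $f$ is divisible by $P_s^h$. Hence $f$ has width at least $4h$ in $a_{t,+}$.

On the other hand, in each monomial of $f$ the exponents of $a_{t,+}$ and $a_{t,-}$ are at least $-h$, and their sum is $\mu_t\le1$. So the exponent of $a_{t,+}$ lies in $[-h,h+1]$. This gives $4h\le2h+1$, a contradiction.

A polynomial of weight zero is constant, and a polynomial of weight $\omega_s$ is a linear combination of $a_{s,+}$ and $a_{s,-}$. ∎

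**Lemma 3.4.** *Let $(x,Q(\Lambda,\Theta))$ be a seed in which $\Lambda$ has no zero row. Let $d$ be reduced with $\Lambda d=0$, and grade by $\hat d$. Then every cluster variable of degree at most $1$ belongs to $x$.*

*Proof.* Let $z$ be such a variable. Let $\pi$ be the homomorphism of Laurent polynomial rings with $x_{s,\varepsilon}\mapsto a_{s,\varepsilon}$ and $x_j\mapsto1$ for $j\in J$.

Apply the same sequence of mutations at core vertices to $x$ and to $a$, obtaining $x'$ and $a'$. By induction on the exchange relations, $\pi(x'_{s,\varepsilon})=a'_{s,\varepsilon}$, while $x'_j=x_j$. Since $z$ is a Laurent polynomial in $x'$, its image $\pi(z)$ is a Laurent polynomial in $a'$. Thus $\pi(z)\in U$. It is homogeneous of the same degree as $z$, so Lemma 3.3 applies to it.

By positivity (F1), no terms of $z$ cancel under $\pi$. Therefore:

$(*)$ Each monomial of $z$ is a Laurent monomial in the $x_j$, $j\in J$, multiplied either by $1$ or by a single variable $x_{s,\varepsilon}$.

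Suppose some $x_j$ occurs in $z$ with negative exponent. By (2.2), the corresponding coefficient is a nonzero multiple of $P_j$. Choose $s$ with $\lambda_{js}\ne0$. One monomial of $P_j$ contains $(x_{s,+}x_{s,-})^{|\lambda_{js}|}$, and the other contains neither variable. So $z$ has width at least $2$ in the sum of the exponents of $x_{s,+}$ and $x_{s,-}$. This contradicts $(*)$.

Hence $z$ is a polynomial in $x$. By (F2), it belongs to $x$. ∎

### 3.3. Rigidity

**Theorem 3.5.** *Let $(x,Q(\Lambda,\Theta))$ and $(y,Q(\Lambda',\Theta'))$ be seeds of the same cluster algebra. Suppose that $\Lambda$ and $\Lambda'$ each have linearly independent rows, and that $\Lambda\mathbf 1=0$. Then a sequence of moves $R_s$ takes the second seed to a relabeling of the first, by a permutation that preserves $J$.*

*Proof.* Grade the cluster algebra by $\deg x_{s,\varepsilon}=1$ and $\deg x_j=0$. By Lemma 3.4, every cluster variable other than the $x_j$, $j\in J$, has positive degree.

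Consider any seed $(y'',Q(\Lambda'',\Theta''))$ obtained from the second seed by moves. The rows of $\Lambda''$ are independent, by Lemma 3.1. By Lemma 3.2, the degree vector of this seed is $\hat d$ for some $d$ with $\Lambda''d=0$. The $|J|$ variables $y''_j$ have degree zero, so they are exactly the $x_j$. The other entries of $y''$ are distinct from these, so $d_s\ge1$ for all $s$.

Among these seeds, choose one that minimizes the positive integer $\sum_sd_s$. The move $R_s$ replaces $d_s$ by $\sum_tc_{st}d_t-d_s$, so minimality implies that $d$ is reduced.

Now apply Lemma 3.4 to this seed. Every entry of $x$ has degree at most $1$, and therefore belongs to $y''$. Thus $y''$ is a relabeling of $x$. The relabeling preserves degrees, so it preserves $J$. By (F3), it also identifies the two quivers. ∎

## 4. Cosets as mutation classes

### 4.1. A reflection group

Let $G$ be the free product of five groups of order two, with generators $r_0,\dots,r_4$. Its center is trivial. Let $L=\mathbb Z^5$, with basis $\alpha_0,\dots,\alpha_4$ and symmetric bilinear form
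$$\langle\alpha_a,\alpha_a\rangle=2,\qquad\langle\alpha_a,\alpha_b\rangle=-2\quad(a\ne b).$$
The formula $r_av=v-\langle\alpha_a,v\rangle\alpha_a$ defines the geometric representation of the Coxeter group $G$. It is faithful [Hu, §5.4], and we regard $G$ as a subgroup of $GL(L)$.

A *root* is a vector $\beta=u\alpha_a$ with $u\in G$. Its reflection is $r_\beta=ur_au^{-1}$, which acts by $v\mapsto v-\langle\beta,v\rangle\beta$. The form takes only even values, so every root is congruent to a basis vector modulo $2L$. Consequently
$$\langle\beta,\beta'\rangle\equiv2\pmod4\qquad\text{for all roots }\beta,\beta'.\tag{4.1}$$

Fix a list of triples of roots $(\beta_i^1,\beta_i^2,\beta_i^3)$, $1\le i\le k$, that includes the five triples $(\alpha_a,\alpha_a,\alpha_a)$. Put
$$m_i=(r_{\beta_i^1},r_{\beta_i^2},r_{\beta_i^3}),\qquad M=\langle m_1,\dots,m_k\rangle\le G^3.$$
We view elements of $G^3$ as block diagonal matrices acting on $L^3=\mathbb Z^{15}$.

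### 4.2. The quivers

Let $V$ be the Klein four-group, with nontrivial characters $\chi_1,\chi_2,\chi_3:V\to\{\pm1\}$. Put
$$S=\{1,\dots,k\}\times V,\qquad J=\{1,\dots,15\}.$$
The sets $S_i=\{i\}\times V$ are the *blocks*. Let $\Lambda_0$ be the $J\times S$ matrix whose column $(i,g)$ is
$$\bigl(\chi_1(g)\beta_i^1,\ \chi_2(g)\beta_i^2,\ \chi_3(g)\beta_i^3\bigr)\in L^3.$$
Write $\mathbf 1_A$ for the indicator vector of $A\subseteq S$. Orthogonality of characters gives three properties.

- **(L1)** The four columns in each block sum to zero. In particular, $\Lambda_0\mathbf 1=0$.
- **(L2)** The rows of $\Lambda_0$ are independent. Indeed, the combination of the columns in $S_i$ with coefficients $\chi_\nu(g)$ is $4\beta_i^\nu$ in the $\nu$-th copy of $L$, and zero in the other copies. These vectors span $\mathbb Q^{15}$.
- **(L3)** If $A$ is a nonempty proper subset of a block, then $\Lambda_0\mathbf 1_A\ne0$. Indeed, a function on $V$ orthogonal to $\chi_1,\chi_2,\chi_3$ is constant.

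Put $c_{st}=0$ when $s,t$ lie in the same block. For $i\ne i'$, put
$$c_{(i,g),(i',h)}=N+i+i'+\frac12-\frac14\sum_{\nu=1}^3\chi_\nu(g)\chi_\nu(h)\langle\beta_i^\nu,\beta_{i'}^\nu\rangle,\tag{4.2}$$
where the integer $N$ is chosen as follows. The differences $c_{st}-N$ in (4.2) do not depend on $N$. Let $\kappa\ge1$ be an integer bounding their absolute values and those of the entries of $\Lambda_0$. Set
$$N=4k\kappa(\kappa+1)+1.$$
The numbers (4.2) are symmetric, are integers by (4.1), and are at least $N-\kappa\ge4$.

Orthogonality of characters also gives
$$\sum_{g\in V}c_{(i,g),(i',h)}\,\chi_\nu(g)=-\chi_\nu(h)\langle\beta_i^\nu,\beta_{i'}^\nu\rangle\qquad(i\ne i'),\tag{4.3}$$
$$\sum_{t\in S}c_{(i,g),t}=4\sum_{i'\ne i}\bigl(N+i+i'+\tfrac12\bigr)=4(k-2)\,i+\text{constant}.\tag{4.4}$$

Choose a skew-symmetric matrix $E$ with $|e_{st}|=c_{st}$ and $\det E\ne0$. To see that one exists, choose the signs above the diagonal independently and uniformly at random. The mean of $\det E=\operatorname{Pf}(E)^2$ is the sum, over the perfect matchings of $S$, of the products $\prod c_{st}^2$. This sum is positive: one can match two elements of each block with two elements of the cyclically next block. So a suitable $E$ can be found by a finite search, and it satisfies (3.1).

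Finally, let $\Delta=\operatorname{diag}(1,2,\dots,15)$. For $\gamma\in G^3$ define
$$Q_\gamma=Q(\Delta\gamma\Lambda_0,\,0).$$
This is a connected quiver with $8k+15$ vertices. The factor $\Delta$ and the term $i+i'$ in (4.2) serve only to exclude unwanted relabelings.

### 4.3. Block moves

For a subset $A$ of a block, let $R_A$ be the product of the commuting moves $R_s$, $s\in A$. Let $\rho_A$ be the product of the corresponding commuting reflections. We call $R_{S_i}$ a *block move*.

**Lemma 4.1.** *We have $\Lambda_0\rho_{S_i}=m_i\Lambda_0$. The block move $R_{S_i}$ takes $Q_\gamma$ to $Q_{\gamma m_i}$.*

*Proof.* On the columns in $S_i$, both matrices equal $-\Lambda_0$. For $i'\ne i$, equation (4.3) shows that the $\nu$-th component of column $(i',h)$ of $\Lambda_0\rho_{S_i}$ is
$$\chi_\nu(h)\beta_{i'}^\nu+\sum_gc_{(i,g),(i',h)}\chi_\nu(g)\beta_i^\nu=\chi_\nu(h)\bigl(\beta_{i'}^\nu-\langle\beta_i^\nu,\beta_{i'}^\nu\rangle\beta_i^\nu\bigr).$$
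This proves the matrix identity.

It remains to check that $\Theta$ returns to zero. Write $\Delta\gamma\Lambda_0=(\lambda_{js})$. A move in $S_i$ does not change the other columns of $S_i$. By Lemma 3.1, the total change in $\theta_{jj'}$ is therefore
$$\sum_{s\in S_i}\bigl(\lambda_{js}|\lambda_{j's}|-|\lambda_{js}|\lambda_{j's}\bigr).$$
On $S_i$, each row is a multiple of a nontrivial character. It thus has constant absolute value and sum zero, so the displayed sum vanishes. ∎

Call a sequence $A_1,\dots,A_l$ *normal* if each $A_p$ is a nonempty subset of a block, and consecutive sets lie in different blocks. Moves are involutions and commute within a block. Hence every sequence of moves has the same effect on seeds as $R_{A_1},\dots,R_{A_l}$ for some normal sequence, possibly empty.

**Lemma 4.2.** *Let $A_1,\dots,A_l$ be normal with $l\ge1$, and let $v=\rho_{A_1}\cdots\rho_{A_l}\mathbf 1$.*

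(a) *All entries of $v$ are positive, and its maximum is attained only in $A_1$. In particular, $v\ne\mathbf 1$.*

(b) *If $\Lambda_0v=0$, then every $A_p$ is a whole block.*

*Proof.* We use induction on $l$. Let $A_1\subseteq S_i$ and $v'=\rho_{A_2}\cdots\rho_{A_l}\mathbf 1$. The vector $v'$ is positive and attains its maximum somewhere outside $S_i$. This is clear for $l=1$, and follows from (a) by induction otherwise. So every entry of $v'$ is at most $T=\sum_{t\notin S_i}v'_t$.

For $s\notin A_1$ we have $0<v_s=v'_s\le T$. For $s\in A_1$ we have
$$v_s=-v'_s+\sum_{t\notin S_i}c_{st}v'_t,\qquad\text{so}\qquad|v_s-NT|\le(\kappa+1)T.$$
Since $N>\kappa+2$, this proves (a). It also shows that
$$v/T=N\mathbf 1_{A_1}+\xi,\qquad\|\xi\|_\infty\le\kappa+1.$$
If $A_1\ne S_i$, then $\Lambda_0\mathbf 1_{A_1}$ is a nonzero integer vector by (L3). In that case
$$\|\Lambda_0v\|_\infty/T\ge N-4k\kappa(\kappa+1)>0.$$
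Thus $\Lambda_0v=0$ forces $A_1=S_i$. Lemma 4.1 then gives $m_i\Lambda_0v'=0$, and (b) follows by induction. ∎

**Theorem 4.3.** *For $\gamma,\gamma'\in G^3$,*
$$Q_\gamma\sim Q_{\gamma'}\iff\gamma M=\gamma'M.$$
*More precisely, suppose $(x,Q_\gamma)$ and $(y,Q_{\gamma'})$ are seeds of the same cluster algebra. Then some block moves $R_{S_{i_1}},\dots,R_{S_{i_l}}$ with $\gamma'm_{i_1}\cdots m_{i_l}=\gamma$ take $y$ to a relabeling of $x$.*

*Proof.* Lemma 4.1 gives the implication from right to left. It remains to prove the last assertion.

By (L1) and (L2), Theorem 3.5 applies. It gives a normal sequence $A_1,\dots,A_l$ whose moves take the second seed to a relabeling of the first, preserving $J$. In $Q_\gamma$, the signed numbers of arrows from each $j\in J$ to the core sum to zero. This property survives the relabeling, so
$$\Delta\gamma'\Lambda_0\,\rho_{A_1}\cdots\rho_{A_l}\mathbf 1=0.$$
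By Lemma 4.2, each $A_p$ is a block $S_{i_p}$. The resulting quiver is therefore $Q_{\gamma''}$, where $\gamma''=\gamma'm_{i_1}\cdots m_{i_l}$. We have an isomorphism $Q_{\gamma''}\cong Q_\gamma$ preserving $J$, and we must show that $\gamma''=\gamma$.

For each $\nu$, the roots $\beta_i^\nu$ include a basis of $L$. Since the components of $\gamma$ are unimodular, the entries of each row of $\gamma\Lambda_0$ have greatest common divisor $1$. So the arrow multiplicities at the vertex $j\in J$ of $Q_\gamma$ have greatest common divisor $j$. The same holds in $Q_{\gamma''}$. Hence the isomorphism fixes $J$ pointwise.

By (4.4), the total number of core arrows at a core vertex determines its block. So the isomorphism preserves the block of every core vertex. Comparing the arrows between $J$ and the core now gives
$$\gamma''_\nu\beta_i^\nu=\pm\gamma_\nu\beta_i^\nu\qquad\text{for all }i,\nu.$$
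In particular, $\gamma_\nu^{-1}\gamma''_\nu$ sends each $\alpha_a$ to $\pm\alpha_a$, so it commutes with every $r_a$. The center of $G$ is trivial, so $\gamma''=\gamma$. ∎

## 5. The word problem

### Proof of Theorem A

For a word $w$ in $X,Y$, let $\bar w\in G$ be its image under $X\mapsto r_1r_2$, $Y\mapsto r_3r_4$. Let $W_0$ be the empty word. Apply Section 4 to the $k=5(q+1)$ triples
$$(\alpha_a,\ \overline W_b\,\alpha_a,\ \alpha_a),\qquad0\le a\le4,\quad0\le b\le q.$$
The group $M$ is generated by the elements $(r_a,\overline W_br_a\overline W_b^{-1},r_a)$. The quivers have $8k+15=40q+55$ vertices. Put
$$\gamma_w=(1,\ r_0\bar wr_0\bar w^{-1},\ 1),\qquad Q_K=Q_{(1,1,1)},\qquad Q_{K,w}=Q_{\gamma_w}.$$
The matrix $\gamma_w$ is a product of $O(|w|+1)$ matrices from a fixed finite set, so $Q_{K,w}$ is computable in polynomial time. By Theorem 4.3, it suffices to show that $\gamma_w\in M$ if and only if $w=1$ in $K$.

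*Suppose $w=1$ in $K$.* The generators with $b=0$ generate the diagonal of $G^3$. Therefore
$$Z=\{z\in G:(1,z,1)\in M\}$$
is a normal subgroup of $G$. It contains every $r_a\overline W_br_a\overline W_b^{-1}$, so each $\overline W_b$ is central in $G/Z$. The element $\bar w$ is a product of conjugates of the $\overline W_b^{\pm1}$, so it too is central in $G/Z$. Hence $r_0\bar wr_0\bar w^{-1}\in Z$, that is, $\gamma_w\in M$.

*Suppose $w\ne1$ in $K$.* Every permutation of a set is a product of two permutations whose squares are the identity. Indeed, on each finite or infinite cycle, $n\mapsto n+1$ is the composite of $n\mapsto-n$ and $n\mapsto1-n$. We can therefore define a homomorphism $\psi:G\to\operatorname{Sym}(K)$ such that:

- $\psi(r_1r_2)$ and $\psi(r_3r_4)$ are left multiplication by $X$ and by $Y$;
- $\psi(r_0)$ is the transposition of $1$ with some element $u\in K\setminus\{1,w\}$.

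Then $\psi(\overline W_b)=1$ for all $b$. Checking on generators, we see that $\psi(\gamma_1)=\psi(\gamma_2)$ for every $(\gamma_1,\gamma_2,\gamma_3)\in M$. But $\psi(\bar wr_0\bar w^{-1})$ transposes $w$ and $wu$, whereas $\psi(r_0)$ fixes $w$. So $\psi(r_0\bar wr_0\bar w^{-1})\ne1$, and $\gamma_w\notin M$. ∎

### Proof of Corollary B

Borisov [Bor] constructed a finitely presented group with $12$ relators and unsolvable word problem. By [HNN], a countable group with $q$ defining relators embeds in a two-generator group with $q$ defining relators. So there is a group $K$ with two generators, $12$ relators and unsolvable word problem. It is necessarily infinite. Put $Q_*=Q_K$, which has $40\cdot12+55=535$ vertices. Theorem A gives (1).

Either bound in (2) would reduce the problem in (1) to a finite search. Given invariants as in (3), we could decide it by searching in parallel for a mutation sequence and for a separating invariant.

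Adding isolated vertices handles every $n\ge535$. An algorithm for labeled quivers would decide the unlabeled problem, by trying all relabelings.

Finally, mutation equivalence is recursively enumerable. There is a finitely presented group to whose word problem the halting problem many-one reduces [Boo]. Embed it in a finitely presented two-generator group and apply Theorem A. ∎

### Proof of Theorem C

Fix a seed $(x,Q_*)$. The cluster modular group $\Gamma$ is the group of field automorphisms $\varphi$ such that $(\varphi(x),Q_*)$ is a seed of the same cluster algebra. These are the direct cluster automorphisms of [ASS].

Let $H$ be the free product of $k$ groups of order two. It acts on the right, by block moves, on the seeds whose quiver is some $Q_\gamma$. Let $H_0$ be the kernel of the surjection $H\to M$ that sends the $i$-th generator to $m_i$.

For $h\in H_0$, the seed with cluster $x\cdot h$ has quiver $Q_*$, by Lemma 4.1. So there is $\varphi_h\in\Gamma$ with $\varphi_h(x)=x\cdot h$. Field automorphisms commute with the exchange relations, so $h\mapsto\varphi_h$ is a homomorphism. It is injective: grade $x$ by $\hat{\mathbf 1}$, and note that for $h\ne1$ the cluster $x\cdot h$ has a different degree vector, by Lemmas 3.2 and 4.2(a).

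For any $\varphi\in\Gamma$, Theorem 4.3 gives $h\in H_0$ such that $\varphi(x)\cdot h=\varphi\varphi_h(x)$ is a relabeling of $x$. There are finitely many relabelings, so the image of $H_0$ has finite index in $\Gamma$.

Each $m_i$ has determinant $-1$. Hence $H_0$ lies in the subgroup of words of even length in $H$, which is a free group. It is normal there, and has infinite index because $M$ is infinite.

We claim that $H_0\ne1$. Choose a relator $W_b$ that is nontrivial in the free group, and put $z=r_0\overline W_br_0\overline W_b^{-1}$. This is a nontrivial element of even length in $G$, so it has infinite order. The elements $(1,z,1)$ and $(z,z,z)$ generate a copy of $\mathbb Z^2$ in $M$. The virtually free group $H$ contains no such subgroup, which proves the claim.

By Schreier's theorem, a nontrivial normal subgroup of infinite index in a free group is free of infinite rank [LyS, §I.3]. ∎

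## 6. Mutation-acyclicity is decidable

Mutation-acyclicity is certified by a mutation sequence. We show that its failure also has a finite certificate.

In this section, an *algebra* is a quotient $C=\mathbb C D/I$, where $D$ is an acyclic quiver and $I$ is an ideal contained in the span of the paths of length at least two. Modules are finite-dimensional, and $\Sigma_i$ is the simple module at the vertex $i$. Let $\widetilde Q(C)$ be obtained from $D$ by adding one arrow $j\to i$ for each relation from $i$ to $j$ in a minimal set of relations. The number of these arrows is $\dim\operatorname{Ext}^2_C(\Sigma_i,\Sigma_j)$.

An algebra is *quasi-tilted* if it has global dimension at most two and each indecomposable module has projective dimension at most one or injective dimension at most one [HRS]. We use the following published results.

- **(T1)** The mutation-acyclic quivers are exactly the quivers of cluster-tilted algebras [BMR]. Each of them is $\widetilde Q(C)$ for a tilted algebra $C$ [ABS].
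- **(T2)** A tilted algebra has an acyclic quiver, is quasi-tilted, and is derived equivalent to a hereditary algebra [Ha1, HRS].
- **(T3)** If $C$ has global dimension at most two and is derived equivalent to a hereditary algebra, then $\widetilde Q(C)$ is the quiver of a cluster-tilted algebra [Am, §4], [BFPPT].
- **(T4)** A connected quasi-tilted algebra is derived equivalent to a hereditary algebra or to a canonical algebra [HRS, Ha2]. A canonical algebra with weights $p_1,\dots,p_t$ is derived equivalent to a hereditary algebra if and only if $\sum_i(1-1/p_i)<2$ [GL, Le].

Canonical algebras are given by explicit quivers with relations, depending on their weights and on finitely many complex parameters. Those with $\sum_i(1-1/p_i)\ge2$ are called *non-domestic*.

Mutation acts separately on connected components, so let $Q$ be connected. Let $\mathcal X$ be the set of algebras $C=\mathbb CD/I$ such that $D$ is an acyclic subquiver of $Q$ containing every vertex, $\operatorname{gl.dim}C\le2$, and $\widetilde Q(C)\cong Q$. These algebras are connected, since the ends of a relation are joined by a path in $D$.

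An *obstruction* for $C$ is either

(a) an indecomposable module whose projective and injective dimensions are both at least two, or

(b) a derived equivalence between $C$ and a non-domestic canonical algebra.

**Lemma 6.1.** *The quiver $Q$ fails to be mutation-acyclic if and only if every $C\in\mathcal X$ has an obstruction.*

*Proof.* If $Q$ is mutation-acyclic, then $\mathcal X$ contains a tilted algebra, by (T1) and (T2). This algebra has no obstruction, by (T2) and (T4).

Conversely, suppose $C\in\mathcal X$ has no obstruction. Then $C$ is quasi-tilted, and (T4) shows that it is derived equivalent to a hereditary algebra. By (T3) and (T1), $Q$ is mutation-acyclic. ∎

The set $\mathcal X$ can contain continuous families, so we need a uniform bound on the obstructions. The *size* of an obstruction of type (a) is the dimension of the module.

By Rickard's theorem [Ri], an obstruction of type (b) exists exactly when there is a list $T_0,\dots,T_l$ of bounded complexes of finitely generated projective $C$-modules with the following properties in the homotopy category.

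- $\operatorname{Hom}(T_0,T_0[i])=0$ for $i\ne0$, and $\operatorname{End}(T_0)$ is a non-domestic canonical algebra.
- Each later complex is a direct summand of the cone of a map between shifts of earlier complexes, and $T_l=C$.

Such a list has *size at most $m$* if $m$ bounds $l$, the dimension of $\operatorname{End}(T_0)$, the total dimensions of the complexes, and the absolute values of all degrees and shifts that occur. Let $\mathcal X_m\subseteq\mathcal X$ be the set of algebras having an obstruction of size at most $m$.

**Lemma 6.2.** *Given $Q$ and $m$, one can decide whether $\mathcal X_m=\mathcal X$. If $\bigcup_m\mathcal X_m=\mathcal X$, then $\mathcal X_m=\mathcal X$ for some $m$.*

*Proof.* There are finitely many choices of $D$, and each $\mathbb CD$ is finite-dimensional. Specify $I$ by a square complex matrix whose columns span it. We claim that $\mathcal X$ and $\mathcal X_m$ are then defined by first-order formulas in the language of fields, computable from $Q$ and $m$.

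Modules and complexes of bounded size, maps between them, and homotopies are tuples of matrices satisfying polynomial equations. A module is indecomposable if it is nonzero and its only idempotent endomorphisms are $0$ and $1$. Dimensions of Ext groups in a fixed degree are determined by ranks of matrices in the bar resolution. This expresses $\widetilde Q(C)$. It also expresses projectivity and the conditions on projective, injective and global dimension, which are tested by $\operatorname{Ext}^1$, $\operatorname{Ext}^2$ and $\operatorname{Ext}^3$ against simple modules. Finally, canonical algebras of dimension at most $m$ have finitely many weight types, and their parameters and the required isomorphism can be quantified existentially. This proves the claim.

The theory of algebraically closed fields of characteristic zero has effective quantifier elimination. So the sentence $\mathcal X_m=\mathcal X$ is decidable, and all these sets are constructible.

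An irreducible complex variety is not a countable union of proper closed subvarieties. By Noetherian induction, a constructible set covered by countably many constructible sets is covered by finitely many of them. The sets $\mathcal X_m$ increase with $m$, which gives the second assertion. ∎

### Proof of Theorem D

Run two searches in parallel. The first enumerates mutation sequences, looking for one that makes $Q$ acyclic. The second tests whether $\mathcal X_m=\mathcal X$ for $m=1,2,\dots$. The first search succeeds exactly when $Q$ is mutation-acyclic. By Lemmas 6.1 and 6.2, the second succeeds exactly when it is not. This decides mutation-acyclicity.

The statement about pairs follows as in [AHJL, §5.5]. If exactly one quiver is mutation-acyclic, the two are inequivalent. If both are, find acyclic representatives. By [CK, Corollary 4 and its proof], these are mutation equivalent exactly when they are related, up to isomorphism, by mutations at sources and sinks. Such mutations only reorient a fixed graph, so this is a finite check. ∎
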